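\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Gradient estimates for variational systems with linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that vector-valued $BV$ minimizers of $\int\sqrt{1+|Du|^2}$ are smooth and satisfy the Bombieri--De Giorgi--Miranda gradient estimate. More generally, for integrands $f(|Du|)$ of linear growth with $f''$ almost decreasing, all local minimizers are smooth if $\int^\infty\sqrt{tf''(t)}\,dt$ diverges, and some bounded minimizer jumps across a hyperplane if it converges.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of $\R^n$, $n\ge 2$, and let $N\ge 1$. Fix an even function $f\in C^\infty(\R)$ such that
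\begin{equation}\label{H1}
f\ge 0,\qquad f''>0,\qquad \lim_{t\to\infty}f'(t)=1 .
\end{equation}
For $u\in BV_{\rm loc}(\Omega;\R^N)$ we split $Du=\nabla u\,dx+D^su$ into its absolutely continuous and singular parts and set
\[
\F(u,U)=\int_U f(|\nabla u|)\,dx+|D^su|(U),
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. We call $u$ a \emph{local minimizer} if $\F(u,U)\le \F(w,U)$ whenever $U\Subset\Omega$ is open and $w\in BV_{\rm loc}(\Omega;\R^N)$ agrees with $u$ outside a compact subset of $U$. Generalized solutions of the Dirichlet problem are local minimizers.

The model case is
\begin{equation}\label{model}
\int\sqrt{1+|Du|^2}.
\end{equation}
For $N=1$ this is the area of the graph, and local minimizers are smooth. For $N\ge2$ it is no longer the area, and it is a well-known problem whether local minimizers have locally bounded gradient. We answer this question, and we determine how fast $f''$ may decay before regularity is lost. The answer is expressed by the function
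\[
\Psi(t)=\int_0^t\sqrt{sf''(s)}\,ds .
\]
In the two theorems of this introduction we assume that $f''$ is almost decreasing, that is, for some $\Lambda\ge1$,
\begin{equation}\label{H2}
f''(t)\le \Lambda f''(s)\qquad\text{for } 0\le s\le t .
\end{equation}
This holds whenever $f''$ is monotone for large $t$.

\begin{theorem}\label{main}
Assume {\rm(\ref{H1})}, {\rm(\ref{H2})} and $\Psi(\infty)=\infty$. Then every local minimizer $u$ is smooth in $\Omega$. For every ball $B_R(x_0)\subset\Omega$ and every $c\in\R^N$,
\begin{equation}\label{main-est}
\Psi\big(|Du(x_0)|\big)\le C\Big(1+\frac1{R^{n+1}}\int_{B_R(x_0)}|u-c|\Big),
\end{equation}
where $C$ depends only on $n$, $N$ and $f$. In particular, local minimizers of {\rm(\ref{model})} are smooth for all $n$ and $N$, and
\begin{equation}\label{BDM}
|Du(x_0)|\le \exp\Big(C+\frac{C}{R}\sup_{B_R(x_0)}|u-c|\Big).
\end{equation}
\end{theorem}

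For $N=1$, inequality (\ref{BDM}) is due to Bombieri, De Giorgi and Miranda \cite{BDM}. Its generalizations in \cite{LU,Simon}, and recently in \cite{LX,WWXZ}, concern a single equation. Results for systems are usually stated for \emph{$\mu$-elliptic} integrands $F$, those whose Hessian at $\xi$ lies between positive multiples of $(1+|\xi|)^{-\mu}$ and $(1+|\xi|)^{-1}$. The model (\ref{model}) has $\mu=3$. Partial regularity was proved by Anzellotti and Giaquinta \cite{AG}. For radial integrands, Bildhauer \cite{B02,B03} proved everywhere regularity for bounded data when $\mu<3$; see also \cite{MP}. For $\mu=3$ he obtained a minimizer with $|Du|\log^2(1+|Du|)\in L^1_{\rm loc}$. Beck and Schmidt showed that for (\ref{model}) all generalized minimizers belong to $W^{1,1}$ \cite{BS13}, and they proved everywhere gradient regularity for $(1+|Du|^p)^{1/p}$ with $1<p<2$ \cite{BS15}. To our knowledge, the endpoint case (\ref{model}) with $N\geq2$ has remained open. Theorem \ref{main} settles it, and also covers integrands that are not $3$-elliptic. Theorem \ref{general} below covers all smooth radial $3$-elliptic integrands without assuming (\ref{H2}).

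Our proof may be compared with the gradient estimate of Lira and Wanderley for Killing graphs \cite[Section 5]{LW}, which adapts a technique of Korevaar \cite{K88} and Guan \cite{Guan}. That estimate has two ingredients. The first is a lower bound for $LW-\frac2Wg^{ij}W_iW_j$, where $W$ is the area element. The second is the weight $e^{Ku}$, which uses the height to control the one direction in which $L$ degenerates. We show that the first ingredient survives for systems, with a smaller coefficient in front of the gradient term. The height can no longer be used pointwise, because the components of $u$ do not solve $Lu=0$. We use it in integrated form, through a Sobolev inequality on the graphs of the scalar functions $Ku^\alpha$, with $K$ chosen according to the size of $u$. Deriving a Sobolev inequality from a calibration and then applying De Giorgi's iteration are ideas from \cite{Miranda,BDM}.

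Section \ref{prelim} contains the Euler--Lagrange system and the known facts that we use. The estimates involving the height are in Section \ref{section-height}, and Theorem \ref{main} is proved in Section \ref{section-interior}. Section \ref{section-asymptotic} treats entire minimizers. Three computational lemmas are postponed to an appendix.

Section \ref{section-jump} is devoted to the following converse, in which $\mathbb D\subset\R^2$ is the disc of radius $1/2$ centered at the origin.

\begin{theorem}\label{converse}
Assume {\rm(\ref{H1})}, {\rm(\ref{H2})} and $\Psi(\infty)<\infty$. For all $n\ge2$ and $N\ge1$ there is a bounded local minimizer $u$ in $\mathbb D\times\R^{n-2}$ such that
\[
u^1\ge 1\ \text{ a.e.\ in }\{x_1>0\},\qquad u^1\le -1\ \text{ a.e.\ in }\{x_1<0\}.
\]
In particular $u\notin W^{1,1}_{\rm loc}$. Moreover, $u$ is the $L^1_{\rm loc}$ limit of uniformly bounded smooth solutions of the Euler--Lagrange system.
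\end{theorem}

Thus, if $f''(t)$ is comparable to $t^{-\mu}$ at infinity, all local minimizers are regular exactly when $\mu\le3$. If it is comparable to $t^{-3}(\log t)^{-\gamma}$, they are regular exactly when $\gamma\le2$. The earlier examples known to us of interior jumps for $\mu>3$ use integrands that depend on $x$; see \cite{GMS} and \cite[Section 4.4]{B03}. Our criterion is an interior counterpart of the condition $\int^\infty tf''=\infty$, which governs the attainment of boundary data in the scalar case \cite{BBM}. We do not treat non-radial integrands.

\section{Fundamental equations}\label{prelim}

Condition (\ref{H2}) implies
\begin{equation}\label{H3}
tf''(t)\le\Lambda f'(t)\qquad\text{for }t\ge0 .
\end{equation}
Up to the end of the proof of Theorem \ref{general} we assume only (\ref{H1}) and (\ref{H3}), with $\Lambda\ge1$. Fix $t_0\ge1$ with $f'(t_0)\ge1/2$. Unless stated otherwise, $C$ denotes a constant depending only on $n$, $N$, $\Lambda$ and $t_0$. Repeated indices are summed.

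We also need the regularized integrands
\[
g(t)=f(t)+\frac\kappa2t^2,\qquad \kappa\ge0,
\]
which satisfy (\ref{H3}) as well. The Euler--Lagrange system of $\int g(|Du|)$ is
\begin{equation}\label{EL}
\dv z^\alpha=0,\qquad z^\alpha=\frac{g'(v)}{v}Du^\alpha,\qquad v=|Du|,\qquad \alpha=1,\dots,N .
\end{equation}
Note that $|z|=g'(v)$ and $z^\alpha\cdot Du^\alpha=vg'(v)$.

Let $u$ be a smooth solution. On the set $\{v>0\}$ define
\[
\varepsilon=\frac{vg''(v)}{g'(v)}\in(0,\Lambda],\qquad P_{ij}=\frac{u^\alpha_iu^\alpha_j}{v^2},\qquad a=I-P+\varepsilon P,
\]
and write $|\xi|_a^2=a^{ij}\xi_i\xi_j$. The matrix $P$ is nonnegative and has trace one. Hence
\begin{equation}\label{ell}
\min\{1,\varepsilon\}|\xi|^2\le|\xi|_a^2\le\Lambda|\xi|^2 .
\end{equation}
If $\nu$ is a unit vector and $D_Tu$ is the restriction of $Du$ to $\nu^\perp$, then
\begin{equation}\label{tangential}
|D_Tu|^2=v^2(1-P_{ij}\nu_i\nu_j)\le v^2|\nu|_a^2 .
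\end{equation}
Lemma \ref{bochner} in the Appendix gives the basic inequality
\begin{equation}\label{jacobi}
\dv\big(g'(v)\,a\,Dv\big)\ge\frac{g'(v)}{2v}\,|Dv|_a^2\qquad\text{in }\{v>0\}.
\end{equation}

For comparison with \cite{LW}, consider the model (\ref{model}) and put $W=\sqrt{1+v^2}$ and $L=a^{ij}\partial_{ij}$. Then $a^{ij}=\delta_{ij}-u^\alpha_iu^\alpha_j/W^2$, the matrix $Wa$ is divergence free, and (\ref{jacobi}) and (\ref{EL}) give
\[
LW-\frac{3}{2W}a^{ij}W_iW_j\ge0,\qquad
Lu^\alpha=\frac{u^\beta_j}{W^2}\big(u^\alpha_iu^\beta_{ij}-u^\beta_iu^\alpha_{ij}\big).
\]
The last expression vanishes for $N=1$ but not for $N\geq 2$. This is the obstacle to using the test function $e^{Ku}W$ directly.

We shall use three standard facts.

\smallskip
(A) \cite{GS} For continuous $\zeta\ge0$ with compact support, $\int\zeta\,d\F(u,\cdot)$ is lower semicontinuous under $L^1_{\rm loc}$ convergence. The same is true of $\F(u,U)$ for open $U$. If $\rho$ is a mollifier, then $f(|D(u*\rho)|)\le\F(u,\cdot)*\rho$ by Jensen's inequality.

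\smallskip
(B) \cite{Uhl,GM} Locally Lipschitz weak solutions of (\ref{EL}) are smooth. If $|Du|\le T$ in $B_1$, then $Du$ satisfies a H\"older estimate in $B_{1/2}$ with exponent and constant depending only on $n,N,g,T$. Here $g$ can be modified outside the range of $|Du|$, so its behavior at infinity plays no role. If $\kappa>0$, then $g''$ lies between two positive constants, and all $W^{1,2}_{\rm loc}$ weak solutions are locally Lipschitz, hence smooth.

\smallskip
(C) \cite{FF} Every compactly supported integral $(n-1)$-cycle $Z$ in $\R^{n+1}$ bounds a compactly supported integral current whose mass is at most $C(n)\mathbf M(Z)^{n/(n-1)}$.

\section{Height estimates}\label{section-height}

The height controls the total variation of a solution.

\begin{proposition}\label{variation}
Let $u$ be a smooth solution of {\rm(\ref{EL})} in $B_R$ with $\kappa=0$, and let $c\in\R^N$. Then
\[
\int_{B_{R/2}}v\le C\Big(R^n+\frac1R\int_{B_R}|u-c|\Big).
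\]
\end{proposition}

\begin{proof}
Test (\ref{EL}) with $(u-c)\eta$, where $\eta\geq0$ is a cut-off function. Since $|z|\le1$, we get $\int\eta\, vf'(v)\le\int|u-c||D\eta|$. It remains to note that $v\le t_0+2vf'(v)$.
\end{proof}

In the next inequality the height is multiplied by a free parameter $K$. It is important that the constant does not depend on $K$.

\begin{proposition}\label{sobolev}
Let $u$ be a smooth solution of {\rm(\ref{EL})} in $B_1$ with $g'(v)\le3$. For every $K>0$ and every Lipschitz function $\phi\ge0$ with compact support in $B_1\cap\{v>0\}$,
\begin{equation}\label{sob}
\Big(K\int\phi^{\frac n{n-1}}\,vg'(v)\Big)^{\frac{n-1}n}\le C\int\big(|D\phi|+Kv|D\phi|_a\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $A\Subset B_1\cap\{v>0\}$ be an open set with smooth boundary and unit normal $\nu$. Fix $\alpha$; it is not summed until the end of the argument. On $B_1\times\R$, with coordinates $(x,y)$, consider the $n$-form
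\[
\omega=dy\wedge\iota_{z^\alpha}(dx_1\wedge\dots\wedge dx_n).
\]
Its comass is at most $3$. It is closed by (\ref{EL}), and therefore exact. Let $S$ be the current of integration over the graph of $Ku^\alpha|_A$. Then, using (\ref{tangential}) for the inequality,
\[
S(\omega)=K\int_Az^\alpha\cdot Du^\alpha,\qquad
\mathbf M(\partial S)=\int_{\partial A}\sqrt{1+K^2|D_Tu^\alpha|^2}\le\int_{\partial A}\big(1+Kv|\nu|_a\big).
\]

By (C) there is an integral current $S'$ with $\partial S'=\partial S$ and $\mathbf M(S')\le C\,\mathbf M(\partial S)^{n/(n-1)}$. Choose $r<1$ with $A\subset B_r$. The nearest point projection onto $\bar B_r\times\R$ fixes $\partial S$ and does not increase mass, so we may assume that $S'$ is supported in this cylinder. Since $\omega$ is exact, $S(\omega)=S'(\omega)\le3\mathbf M(S')$. Summing over $\alpha$ we find
\begin{equation}\label{iso}
\Big(K\int_Avg'(v)\Big)^{\frac{n-1}n}\le C\int_{\partial A}\big(1+Kv|\nu|_a\big).
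\end{equation}

If $\phi$ is smooth, Sard's theorem allows us to take $A=\{\phi>\lambda\}$ in (\ref{iso}) for almost every $\lambda>0$. Integrate in $\lambda$. Minkowski's inequality on the left and the coarea formula on the right give (\ref{sob}). The Lipschitz case follows by mollification.
\end{proof}

\section{Interior gradient estimates}\label{section-interior}

We begin with an energy estimate. Because of the positive right-hand side of (\ref{jacobi}), it can be obtained with a bounded test function, and no factor $\log v$ appears.

\begin{proposition}\label{caccioppoli}
Let $u$ be a smooth solution of {\rm(\ref{EL})} in $B_1$ with $g'(v)\le3$. For $s\ge t_0$ and $\eta\in C_c^\infty(B_1)$,
\[
\int_{\{v>s\}}\frac{|Dv|_a^2}{v}\,\eta^2\le C\int_{\{v>s\}}v\,|D\eta|^2 .
\]
\end{proposition}

\begin{proof}
The function $h(t)=(1-\sqrt{s/t})_+$ satisfies $0\le h\le1$ and
\[
h'+\frac h{2t}=\frac1{2t}\qquad\text{for }t>s .
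\]
Multiplying (\ref{jacobi}) by $h(v)\eta^2$ and integrating by parts, we obtain
\[
\int_{\{v>s\}}g'(v)\frac{|Dv|_a^2}{2v}\,\eta^2\le2\int_{\{v>s\}}g'(v)\,|\eta|\,|Dv|_a|D\eta|_a .
\]
On $\{v>s\}$ we have $1/2\le g'(v)\le3$. The claim follows from the Cauchy--Schwarz inequality and (\ref{ell}).
\end{proof}

For $\tau>0$ put
\[
\psi_\tau(t)=\min\Big\{\sqrt{tf''(t)},\ \frac\tau t\Big\}.
\]
The gradient bound will be any number $T>\tau$ such that
\begin{equation}\label{T}
\int_\tau^T\psi_\tau(t)\,dt\ge\tau .
\end{equation}

\begin{proposition}\label{apriori}
There is a constant $C_0=C_0(n,N,\Lambda,t_0)$ with the following property. Let $u$ be a smooth solution of {\rm(\ref{EL})} in $B_R$ with $g'(v)\le3$, and let
\[
\tau\ge C_0\Big(1+R^{-n}\int_{B_R}v\Big).
\]
If $T$ satisfies {\rm(\ref{T})}, then $v\le T$ in $B_{R/2}$.
\end{proposition}

\begin{proof}
Replacing $u$ by $u(Rx)/R$ we may assume that $R=1$. We take $C_0\ge t_0$ and set
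\[
K=\frac1\tau,\qquad \chi(t)=K\int_\tau^{\max\{t,\tau\}}\psi_\tau,\qquad V=\chi(v).
\]
The function $\chi$ is strictly increasing on $[\tau,\infty)$, and $\chi(T)\ge1$.

We have $\varepsilon\ge vf''(v)/3$, and $vf''(v)\le\Lambda$ by (\ref{H3}). Hence (\ref{ell}) gives $\sqrt{vf''(v)}\,|Dv|\le\sqrt{3\Lambda}\,|Dv|_a$. Also $Kv\psi_\tau(v)\le1$. It follows that on $\{v>\tau\}$
\begin{equation}\label{DV}
|DV|+Kv|DV|_a=K\psi_\tau(v)\big(|Dv|+Kv|Dv|_a\big)\le CK|Dv|_a .
\end{equation}

For $j\ge0$ define
\[
k_j=1-2^{-j},\qquad r_j=\tfrac12+2^{-j-1},\qquad A_j=\{V>k_j\}\cap B_{r_j},\qquad Y_j=K\int_{A_j}v .
\]
Observe that $\{V>k_j\}=\{v>s_j\}$ for some $s_j\ge\tau$. Choose $\eta\in C_c^\infty(B_{r_j})$ with $0\le\eta\le1$, $\eta=1$ on $B_{r_{j+1}}$ and $|D\eta|\le C2^j$. The function
\[
\phi=\eta\min\big\{2^{j+1}(V-k_j)_+,\,1\big\}
\]
is admissible in Proposition \ref{sobolev}. It vanishes outside $A_j$ and equals $1$ on $A_{j+1}$, where $g'(v)\ge1/2$. Therefore (\ref{sob}) and (\ref{DV}) yield
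\[
Y_{j+1}^{\frac{n-1}n}\le C\int_{A_j}\big(|D\eta|+Kv|D\eta|_a\big)+C2^jK\int_{A_j}\eta\,|Dv|_a .
\]
Since $Kv\ge1$ on $A_j$, the first integral is at most $C2^jY_j$. For the second, Proposition \ref{caccioppoli} gives
\[
K\int_{A_j}\eta\,|Dv|_a\le K\Big(\int_{A_j}\frac{|Dv|_a^2}v\,\eta^2\Big)^{1/2}\Big(\int_{A_j}v\Big)^{1/2}\le C2^jY_j .
\]
Altogether,
\[
Y_{j+1}\le\big(C4^jY_j\big)^{\frac n{n-1}} .
\]

The exponent is larger than one, so $Y_j\to0$ provided that $Y_0$ is below a positive constant depending only on $n$ and $C$; see \cite[Lemma 7.1]{Giusti}. By the choice of $K$ we have $Y_0\le1/C_0$, so this holds if $C_0$ is large. Consequently the open set $\{V>1\}\cap B_{1/2}$ has measure zero, and is empty. Since $V>1$ wherever $v>T$, the proposition is proved.
\end{proof}

We now pass from smooth solutions to arbitrary local minimizers.

\begin{theorem}\label{general}
Assume {\rm(\ref{H1})} and {\rm(\ref{H3})}. There is a constant $C_1=C_1(n,N,\Lambda,t_0)$ with the following property. Let $u$ be a local minimizer in $\Omega$, let $\bar B_R\subset\Omega$, and let
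\[
\tau\ge C_1\big(1+R^{-n}|Du|(B_R)\big).
\]
If $T$ satisfies {\rm(\ref{T})}, then $u$ is smooth in $B_{R/4}$ and $|Du|\le T$ there.
\end{theorem}

If $f''(t)\ge c(1+t)^{-3}$, then (\ref{T}) holds with $T=\tau e^{C\tau}$, where $C$ depends on $c$. Hence the theorem applies to every smooth radial $3$-elliptic integrand of linear growth.

\begin{proof}
Assume that $R=1$ and write $B=B_{3/4}$. Let $w_k$ be the mollification of $u$ at scale $1/k$, for $k$ large, and put
\[
\kappa_k=\frac1k\Big(1+\int_B|Dw_k|^2\Big)^{-1},\qquad g_k(t)=f(t)+\frac{\kappa_k}2t^2 .
\]
Let $u_k$ minimize $\int_Bg_k(|Dw|)$ in $w_k+W^{1,2}_0(B;\R^N)$. It is smooth in $B$ by (B). We extend it by $w_k$ to $B_1\setminus B$ and write $v_k=|Du_k|$. Since $(t-t_0)/2\le f(t)-f(0)\le t$ for $t\geq0$, comparison with $w_k$ gives
\begin{equation}\label{energy}
\int_Bv_k+\kappa_k\int_Bv_k^2\le2|Du|(B_1)+t_0|B|+1=:M .
\end{equation}

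We first check that $g_k'(v_k)\le3$ in $B_{1/2}$ for large $k$. On the set $\{v_k>1/\kappa_k\}$ we have
\[
1\le\frac{g_k'(v_k)}{\kappa_kv_k}\le2,\qquad \frac12\le\varepsilon\le\Lambda .
\]
By (\ref{jacobi}), the function $(v_k^2-\kappa_k^{-2})_+$ is therefore a weak subsolution in $B$ of a linear equation in divergence form whose coefficient matrix has eigenvalues in $[1/2,2\Lambda]$. This matrix is $g_k'(v_k)a/(\kappa_kv_k)$ on that set and the identity elsewhere. The local maximum principle \cite[Theorem 4.1]{HL} and (\ref{energy}) give
\[
\sup_{B_{1/2}}v_k^2\le\kappa_k^{-2}+C\int_Bv_k^2\le\kappa_k^{-2}+CM\kappa_k^{-1}\le4\kappa_k^{-2}
\]
for large $k$. Hence $g_k'(v_k)\le1+\kappa_kv_k\le3$ in $B_{1/2}$.

If $C_1$ is large enough, (\ref{energy}) shows that Proposition \ref{apriori} applies to $u_k$ in $B_{1/2}$. Thus, for large $k$,
\begin{equation}\label{uk}
|Du_k|\le T\qquad\text{in }B_{1/4}.
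\end{equation}

It remains to transfer this bound to $u$. Choose $r\in(3/4,1)$ with $|Du|(\partial B_r)=0$. By (\ref{energy}) and the Poincar\'e inequality for $u_k-w_k$, a subsequence of $u_k$ converges in $L^1(B_1)$ to some $\tilde u\in BV$ which agrees with $u$ outside $\bar B$. By (A) and the minimality of $u$,
\begin{equation}\label{limsup}
\limsup_{k\to\infty}\big(\F(w_k,B_r)-\F(u_k,B_r)\big)\le\F(u,B_r)-\F(\tilde u,B_r)\le0 .
\end{equation}
Let $F(\xi)=f(|\xi|)$ and
\[
E(\xi,\xi')=F(\xi)-F(\xi')-DF(\xi')(\xi-\xi')\ge0 .
\]
Testing the Euler--Lagrange system of $u_k$ with $w_k-u_k$ we get
\begin{align*}
\int_BE(Dw_k,Du_k)+\frac{\kappa_k}2\int_B|Dw_k-Du_k|^2
&=\int_B\big(g_k(|Dw_k|)-g_k(v_k)\big)\\
&\le\F(w_k,B_r)-\F(u_k,B_r)+\frac1{2k}.
\end{align*}
By (\ref{limsup}), $\int_BE(Dw_k,Du_k)\to0$ along the subsequence. Since $F$ is convex and $D^2F>0$, there is $c>0$ such that
\[
E(\xi,\xi')\ge c\min\{|\xi-\xi'|^2,|\xi-\xi'|\}\qquad\text{whenever }|\xi'|\le T .
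\]
In view of (\ref{uk}), it follows that $Dw_k-Du_k\to0$ in $L^1(B_{1/4})$. Hence $Du_k\to Du$ in $B_{1/4}$ in the sense of distributions. We conclude that $u$ is Lipschitz in $B_{1/4}$ with $|Du|\le T$. It is then a weak solution of (\ref{EL}) with $\kappa=0$, and it is smooth by (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B_R(x_0)\subset\Omega$ and put
\[
\tau=C_1\big(1+(R/2)^{-n}|Du|(B_{R/2}(x_0))\big).
\]
By Lemma \ref{integrals}(a) there is $T$ satisfying (\ref{T}) with $\Psi(T)\le C\tau$. Theorem \ref{general} shows that $u$ is smooth near $x_0$ and that $\Psi(|Du(x_0)|)\le C\tau$. Since $x_0$ is arbitrary, $u$ is smooth in $\Omega$, and Proposition \ref{variation} gives (\ref{main-est}).

For $f(t)=\sqrt{1+t^2}$ the function $f''=(1+t^2)^{-3/2}$ is decreasing on $[0,\infty)$, and $\sqrt{tf''}\ge1/(2t)$ for $t\ge1$. Hence $\Psi(t)\ge\frac12\log t$ for $t\geq1$, and (\ref{BDM}) follows.
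\end{proof}

\section{Discontinuous minimizers}\label{section-jump}

In this section we assume (\ref{H1}), (\ref{H2}) and $\Psi(\infty)<\infty$, and we take $\kappa=0$. For $n=2$ and $N=1$, at points where the gradient does not vanish, equation (\ref{EL}) is equivalent to
\[
Qu:=u_{ee}+\varepsilon(|Du|)\,u_{\nu\nu}=0,\qquad \varepsilon(t)=\frac{tf''(t)}{f'(t)},
\]
where $\nu=Du/|Du|$ and $e$ is a unit vector orthogonal to $\nu$. We use a barrier with infinite slope along a line, in the manner of the classical non-existence arguments for the Dirichlet problem \cite{Serrin,BBM}. Lemma \ref{barrier} provides a continuous function $b\ge0$ on $[0,\frac12]\times[-\frac12,\frac12]$, smooth for $x_1>0$, such that
\begin{equation}\label{b}
Db\neq0\ \text{ and }\ Qb>0\quad\text{for }x_1>0,\qquad b(0,x_2)=0,\qquad\lim_{x_1\downarrow0}\frac{b(x_1,x_2)}{x_1}=\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{converse}]
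Let $H=1+\max b$. Let $\beta$ be a smooth, odd, nondecreasing function with $\beta=1$ on $[1,\infty)$, and put $\beta_k(x)=H\beta(kx_1)$ for $k\ge3$. Smooth data on a disc satisfy the bounded slope condition. By the Hilbert--Haar theorem \cite[Chapter 1]{Giusti}, $\F(\cdot,\mathbb D)$ has a unique minimizer $u_k$ among the Lipschitz functions equal to $\beta_k$ on $\partial\mathbb D$, and $|u_k|\le H$. This minimizer is odd in $x_1$ by uniqueness, and it is a smooth solution of (\ref{EL}) in $\mathbb D$ by (B).

We claim that $u_k\ge1$ on $G=\bar{\mathbb D}\cap\{x_1\ge1/k\}$. Put $b_k(x)=1+b(x_1-1/k,x_2)$, and suppose that $b_k-u_k$ has a positive maximum on $G$.
\begin{itemize}
\item The maximum is not attained on $\partial\mathbb D$, where $b_k\le H=u_k$.
\item It is not attained on $\mathbb D\cap\{x_1=1/k\}$, because $b_k$ has infinite slope in the direction $x_1$ there.
\item At an interior maximum we would have $Db_k=Du_k\ne0$ and $D^2b_k\le D^2u_k$. This gives $Qb_k\le Qu_k=0$, contrary to (\ref{b}).
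\end{itemize}
Hence $u_k\ge b_k\ge1$ on $G$. By symmetry, $u_k\le-1$ where $x_1\le-1/k$.

The energies $\F(u_k,\mathbb D)\le\F(\beta_k,\mathbb D)$ are bounded, so a subsequence of $u_k$ converges in $L^1(\mathbb D)$ to a $BV$ function. From now on we identify $u_k$ with the map $x\mapsto(u_k(x_1,x_2),0,\dots,0)$ from $\mathbb D\times\R^{n-2}$ to $\R^N$, which is a smooth solution of (\ref{EL}). The corresponding limit $u$ is bounded and satisfies the inequalities stated in the theorem.

To see that $u$ is a local minimizer, let $w\in BV_{\rm loc}$ agree with $u$ outside a compact set $Z$. Let $\zeta\ge0$ be a smooth cut-off function equal to $1$ near $Z$, and let $w_\delta$ be a mollification of $w$. By convexity, (\ref{EL}) and the bound $|z|\le1$,
\[
\int\zeta f(|Du_k|)\le\int\zeta f(|Dw_\delta|)+\int|w_\delta-u_k||D\zeta| .
\]
Let $k\to\infty$ and then $\delta\to0$. The last term tends to zero, so (A) gives $\int\zeta\,d\F(u,\cdot)\le\int\zeta\,d\F(w,\cdot)$. The two measures agree outside $Z$. Therefore $\F(u,Z)\le\F(w,Z)$, which proves the minimality of $u$.
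\end{proof}

\section{Asymptotic behavior}\label{section-asymptotic}

The scale invariance of (\ref{main-est}) gives a Bernstein type theorem. It applies in particular to (\ref{model}), for all $n$ and $N$.

\begin{theorem}
Assume {\rm(\ref{H1})}, {\rm(\ref{H2})} and $\Psi(\infty)=\infty$. If $u:\R^n\to\R^N$ is a local minimizer and $|u(x)|\le M(1+|x|)$ for some $M$, then $u$ is affine.
\end{theorem}

\begin{proof}
Fix $x_0$ and let $R\to\infty$ in (\ref{main-est}), with $c=0$. This gives $\Psi(|Du(x_0)|)\le C(1+M)$ with $C$ independent of $x_0$. Hence $Du$ is bounded on $\R^n$. Applying the H\"older estimate in (B) to $u(Rx)/R$, we find $\gamma>0$ and $C'$, independent of $R$, such that
\[
|Du(x)-Du(0)|\le C'(|x|/R)^\gamma\qquad\text{for }|x|<R/2 .
\]
Letting $R\to\infty$ we see that $Du$ is constant.
\end{proof}

\section{Appendix}

The first lemma is the counterpart for systems of the formula for $LW-\frac2Wg^{ij}W_iW_j$ in the appendix of \cite{LW}. Its proof uses a refinement of Kato's inequality that comes from the symmetry of second derivatives.

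\begin{lemma}\label{bochner}
Every smooth solution of {\rm(\ref{EL})} satisfies {\rm(\ref{jacobi})}.
\end{lemma}

\begin{proof}
Put $\sigma=g'(v)/v$. Then
\[
\partial_kz^\alpha_i=\sigma\Big(u^\alpha_{ik}+(\varepsilon-1)\frac{u^\alpha_iv_k}v\Big).
\]
Using $u^\alpha_ku^\alpha_{ik}=vv_i$ we obtain
\[
u^\alpha_k\,\partial_kz^\alpha_i=g'(v)a^{ik}v_k,\qquad
u^\alpha_{ik}\,\partial_kz^\alpha_i=\sigma\big(|D^2u|^2+(\varepsilon-1)|Dv|^2\big).
\]
Since $\partial_i\partial_kz^\alpha_i=0$, the divergence of the first expression equals the second:
\begin{equation}\label{identity}
\dv\big(g'(v)\,a\,Dv\big)=\frac{g'(v)}v\big(|D^2u|^2+(\varepsilon-1)|Dv|^2\big).
\end{equation}

In the rest of the proof all sums are displayed. Adding zero components to $u$ if necessary, we may assume that $N\ge n$. At a given point choose orthonormal coordinates in $\R^n$ and $\R^N$ such that $u^\alpha_i=\lambda_i\delta^\alpha_i$, and put $\theta_i=\lambda_i^2/v^2$. Then $a$ is diagonal with entries $1-\theta_k+\varepsilon\theta_k$, and $vv_k=\sum_j\lambda_ju^j_{jk}$. Let
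\[
q_k=(u^k_{kk})^2+2\sum_{j\ne k}(u^j_{jk})^2 .
\]
For $j\ne k$ the equal entries $u^j_{jk}$ and $u^j_{kj}$ both occur in $|D^2u|^2$, and different ordered pairs $(j,k)$ give different entries. Hence $|D^2u|^2\ge\sum_kq_k$. By the Cauchy--Schwarz inequality,
\[
v^2v_k^2\le\Big(\lambda_k^2+\frac12\sum_{j\ne k}\lambda_j^2\Big)q_k=\frac{v^2(1+\theta_k)}2\,q_k .
\]
Since $0\le\theta_k\le1$, it follows that
\[
|D^2u|^2+(\varepsilon-1)|Dv|^2\ge\sum_k\Big(\frac{1-\theta_k}{1+\theta_k}+\varepsilon\Big)v_k^2\ge\frac12\sum_k(1-\theta_k+\varepsilon\theta_k)v_k^2=\frac12|Dv|_a^2 .
\]
Inserting this in (\ref{identity}) proves the lemma.
\end{proof}

\begin{lemma}\label{integrals}
Assume {\rm(\ref{H1})} and {\rm(\ref{H2})}.

{\rm(a)} If $\Psi(\infty)=\infty$, then for every $\tau>0$ there is $T$ satisfying {\rm(\ref{T})} with $\Psi(T)\le C(\Lambda)\tau$.

{\rm(b)} If $\Psi(\infty)<\infty$, then $\int_0^\infty\sqrt{1-f'(t)}\,dt<\infty$.
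\end{lemma}

\begin{proof}
(a) Let $\ell=(e^3\Lambda)^{1/2}$ and define $T$ by $\Psi(T)=(\ell+e\sqrt\Lambda)\tau$. Since $tf''\le\Lambda$, we have $\Psi(e\tau)\le e\sqrt\Lambda\,\tau$, and so $T>e\tau$.

Suppose first that $t_1^3f''(t_1)\ge\ell^2\tau^2$ for some $t_1\in[e\tau,T]$. By (\ref{H2}), $t^3f''(t)\ge\tau^2$ on $[t_1/e,t_1]$. On this interval $\psi_\tau=\tau/t$, whose integral is $\tau$.

If there is no such $t_1$, then $\psi_\tau\ge\ell^{-1}\sqrt{tf''}$ on $[e\tau,T]$. The integral in (\ref{T}) is then at least $\ell^{-1}(\Psi(T)-\Psi(e\tau))\ge\tau$.

(b) Put $d_j=\sqrt{2^jf''(2^j)}$. By (\ref{H2}),
\[
1-f'(2^k)=\int_{2^k}^\infty f''\le\Lambda\sum_{j\ge k}d_j^2,\qquad 2^jd_j\le C(\Lambda)\big(\Psi(2^j)-\Psi(2^{j-1})\big).
\]
Therefore
\[
\int_1^\infty\sqrt{1-f'}\le\sqrt\Lambda\sum_{k\ge0}2^k\sum_{j\ge k}d_j\le2\sqrt\Lambda\sum_{j\ge0}2^jd_j\le C(\Lambda)\Psi(\infty).\qedhere
\]
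\end{proof}

\begin{lemma}\label{barrier}
Assume {\rm(\ref{H1})}, {\rm(\ref{H2})} and $\Psi(\infty)<\infty$. Then there is a continuous function $b\ge0$ on $[0,\frac12]\times[-\frac12,\frac12]$ which is smooth for $x_1>0$ and satisfies {\rm(\ref{b})}.
\end{lemma}

\begin{proof}
Define $p:(0,1]\to(0,\infty)$ by
\[
1-f'(p(s))=\frac{s^2}{128\Lambda}.
\]
The function $p$ is smooth and decreasing, and it tends to infinity as $s\downarrow0$. Moreover $f'(p)\ge1/2$ and $f''(p)|p'|=s/(64\Lambda)$. By Lemma \ref{integrals}(b),
\[
\int_0^1p(s)\,ds=p(1)+\sqrt{128\Lambda}\int_{p(1)}^\infty\sqrt{1-f'(t)}\,dt<\infty .
\]
Set
\[
s(x)=x_1e^{x_2^2}\in[0,1),\qquad b(x)=\int_0^{s(x)}p(r)\,dr .
\]
All the required properties are clear except $Qb>0$.

We have $s_1=e^{x_2^2}$, $s_2=2x_2s$, $s_{11}=0$, $s_{12}=2x_2s_1$ and $s_{22}=(2+4x_2^2)s$. On the rectangle, $s_1^2\le|Ds|^2\le\frac54s_1^2$, so $1\le|Ds|\le2$. With $\nu=Ds/|Ds|$ and $e\perp\nu$,
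\begin{align*}
|Ds|^2s_{ee}&=s_{22}s_1^2-2s_{12}s_1s_2=(2-4x_2^2)\,s\,s_1^2\ge s\,s_1^2,\\
|Ds|^2s_{\nu\nu}&=2s_{12}s_1s_2+s_{22}s_2^2\ge0 .
\end{align*}
In particular $s_{ee}\ge s/2$. Since $p\le|Db|\le2p$, condition (\ref{H2}) gives $\varepsilon(|Db|)\le4\Lambda\,pf''(p)$. We conclude that, for $x_1>0$,
\[
Qb=p\,s_{ee}+\varepsilon(|Db|)\big(p'|Ds|^2+p\,s_{\nu\nu}\big)\ge p\Big(\frac s2-16\Lambda f''(p)|p'|\Big)=\frac{ps}4>0 .\qedhere
\]
\end{proof}

\end{document}
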